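\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,{\rm d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Insufficiency of Knapp's condition]{Knapp's condition does not imply Fourier restriction\\ for smooth hypersurfaces of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $d\geq4$, we construct a smooth hypersurface of finite type in $\R^d$ whose surface measure passes all Knapp tests for the extension estimate
\[\|\widehat{f\sigma}\|_{L^q(\R^d)}\leq C\|f\|_{L^2(\sigma)},\]
and for which this estimate is false. In fact, no nontrivial $L^p$--$L^q$ estimate holds on the line predicted by Knapp's examples. Thus Knapp's examples, which Ikromov--M\"uller showed to be sharp in $\R^3$, do not characterize Fourier restriction to smooth hypersurfaces in any higher dimension. For every $k$, we also construct a $C^k$ surface in $\R^3$, of type independent of $k$, for which they predict the wrong critical exponent.
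\end{abstract}

\maketitle

\section{Introduction}

A \emph{Knapp example} for the Fourier extension estimate
\begin{equation}\label{eq_ext}
\|\widehat{f\sigma}\|_{L^q(\R^d)}\leq C\|f\|_{L^p(\sigma)},\quad\text{where}\quad
\widehat{f\sigma}(x):=\int_S e^{ix\cdot\xi}f(\xi)\d\sigma(\xi),
\end{equation}
is the indicator function of a convex body $K\subset\R^d$. Here, $\sigma$ is the surface measure of a compact piece of hypersurface $S\subset\R^d$, and $1<p\leq\infty$, $q<\infty$. The extension of $\mathbf 1_K$ is comparable to $\sigma(K)$ on a set of measure comparable to $|K|^{-1}$. Hence \eqref{eq_ext} forces the following property with $\theta=p'/q$.

\begin{definition}
The hypersurface $S$ satisfies \emph{Knapp's condition with exponent $\theta$} if there exists $C<\infty$ such that
\begin{equation}\label{eq_knapp}
\sigma(K)\leq C|K|^\theta\quad\text{for every convex body }K\subset\R^d.
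\end{equation}
\end{definition}

Inequality \eqref{eq_knapp} is also known as Oberlin's curvature condition; see \cite{Ob01,Gr19}. A basic question of restriction theory is whether it is also sufficient when $p=2$, that is, whether Knapp's examples are the only obstruction to a Stein--Tomas inequality.

The answer is affirmative if the Gaussian curvature does not vanish \cite{St93,To75}, and for convex hypersurfaces of finite line type \cite{Io99}. The deepest result is due to Ikromov and M\"uller \cite{IM16}. They determined the $L^2$-restriction range near any point of a real-analytic surface of finite type in $\R^3$, and more generally of a smooth one satisfying their Condition~(R). This range is the one allowed by Knapp's examples, endpoint included.

For general fractal measures, arithmetic progressions are a further obstruction, as Hambrook and {\L}aba showed in \cite{HL13}. Smooth manifolds can also misbehave when they oscillate: Sj\"olin \cite{Sj74} found a flat plane curve for which restriction with affine arclength fails. That failure, however, is detected by a Knapp example. To our knowledge, the question has remained open for the surface measure of smooth hypersurfaces in $\R^d$, $d\geq4$. Our main result answers it in the negative.

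We say that the graph of a function $\phi$ has \emph{type at most $N$} if, at every point, some partial derivative of $\phi$ of order between $2$ and $N$ is nonzero.

\begin{theorem}\label{thm_smooth}
Assume $d\geq4$, and let $m\geq90$ be an even integer. There exist $\phi\in C^\infty(\R^{d-1})$ and a compact neighbourhood $D$ of the origin such that the graph $S$ of $\phi$ over $D$ has type at most $2m$ and satisfies Knapp's condition with exponent $1/m$, but \eqref{eq_ext} fails for every $1<p\leq\infty$ and $q=mp'$. More precisely, there exist radii $R_n\to\infty$ and sets $A_n\subset S$ of positive measure such that, for all these $p,q$,
\begin{equation}\label{eq_logloss}
\|\widehat{\mathbf 1_{A_n}\sigma}\|_{L^{q,\infty}(B_{R_n})}\geq(\log R_n)^{\frac1{p'}-\frac1q-o(1)}\,\|\mathbf 1_{A_n}\|_{L^p(\sigma)},\quad\text{as }n\to\infty.
\end{equation}
\end{theorem}

In particular, the $L^2$--$L^{2m}$ estimate holds uniformly over all Knapp examples, and fails even in the restricted weak sense. The loss in \eqref{eq_logloss} is logarithmic. Under finite smoothness it becomes a power, and it already occurs in three dimensions.

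\begin{theorem}\label{thm_finite}
Assume $d\geq3$, let $m\geq90$ be an even integer, and let $k\geq m$. There exist a compact graph $S\subset\R^d$ of class $C^k$ and type at most $m$, and numbers $\theta>\delta>0$, such that $S$ satisfies Knapp's condition with exponent $\theta$, but \eqref{eq_ext} fails whenever $p'/q\geq\theta-\delta$.
\end{theorem}

So no finite amount of smoothness, however large compared to the type, guarantees that Knapp's examples give the critical exponent in $\R^3$. This may be compared with the power loss found by Cairo and Zhang \cite{CZ25} for the Mizohata--Takeuchi inequality on $C^k$ hypersurfaces.

Two questions are not decided here. We do not address real-analytic hypersurfaces. Nor do we address whether, for $C^\infty$ hypersurfaces, \eqref{eq_knapp} implies the $L^2$--$L^q$ estimate in the open range $q>2/\theta$. The number $90$ has not been optimized.

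\medskip

The hypersurface of Theorem \ref{thm_smooth} is, for $d=4$, the graph of
\[
\phi(t,y,z)=\big((y-t^2)(z-t^3)-w(t)\big)^m+v(t),
\]
where $v$ and $w$ vanish to infinite order at $t=0$. If $v=w=0$, then the zero set of $\phi$ consists of two sheets which cross along a twisted cubic. A horizontal slab of thickness $\eps$ then has measure $\eps^{1/m}\log(1/\eps)$; this is the logarithm attached to a normal crossing, familiar from Varchenko's work \cite{Va76}. The function $w$ separates the sheets, and thereby stops the growth of the logarithm at a large value $M$. The function $v$ is a fast staircase which distributes the excess evenly among $M$ heights. A convex set thin enough to feel the large logarithm essentially meets only one of these heights at a time, so Knapp's condition survives. But the heights form an arithmetic progression, and so, as in \cite{HL13}, the $M$ pieces interfere constructively on a large set.

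\subsection{Structure of the paper}
The hypersurfaces are defined in \S\ref{sec_construction}. We verify Knapp's condition in \S\ref{sec_upper}. In \S\ref{sec_lower}, we exhibit the test functions and deduce both theorems.

\subsection{Notation}
We write $X\lesssim Y$ if $X\leq CY$ for a constant $C$ depending at most on $d,m,k$. Further dependencies appear as subscripts. Lebesgue measure is denoted by $|\cdot|$, the ball of radius $R$ about the origin by $B_R$, and $x\vee y:=\max\{x,y\}$, $x\wedge y:=\min\{x,y\}$.

\section{Construction of the hypersurfaces}\label{sec_construction}

Fix an even integer $m\geq90$. We treat the two theorems together. Case A leads to Theorem \ref{thm_smooth} and Case B leads to Theorem \ref{thm_finite}. In each case we first work in the lowest dimension $d=N+1$. With $\kappa:=12k+4$, the parameters are as follows:
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c|c}
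&N&\theta&\omega(t)&G(x)&M_n&w_n\\ \hline
\text{Case A}&3&\frac1m&\exp(-|t|^{-1/2})&1+\log\frac1x&2^{n^2}&e^{-M_n}\\
\text{Case B}&2&\frac1m\left(1+\frac1{2\kappa}\right)&t^\kappa&x^{-1/(2\kappa)}&4^n&M_n^{-2\kappa}
\end{array}
\]
Here, $n\geq1$ and $\omega(0):=0$. Set $L_n:=\omega(2^{-n})$. In both cases $G$ is decreasing on $(0,1]$, and
\begin{equation}\label{eq_param}
G(\omega(t))\leq2|t|^{-\frac12}\quad(0<|t|\leq1),\qquad G(w_n)\leq2M_n,\qquad w_n\leq L_n\leq\tfrac14,\qquad N\theta\leq\tfrac1{30}.
\end{equation}

Divide $I_n:=[2^{-n},2^{1-n}]$ into intervals of length $M_n^{-3}$, called \emph{cells}. Label the cells $c$ cyclically, from left to right, by $j(c)\in\{1,\ldots,M_n\}$. The \emph{plateau} of a cell is its concentric subinterval of relative length $1-M_n^{-2}$. If $T_n\subset I_n$ denotes the union of the plateaus, then
\begin{equation}\label{eq_plateau}
|T_n|\geq2^{-n-1},\qquad|I_n\setminus T_n|\leq M_n^{-2}.
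\end{equation}
For each cell, choose a smooth function $0\leq\chi_c\leq1$ which is supported in the interior of $c$, equals $1$ on its plateau, and satisfies $|\chi_c^{(i)}|\lesssim_iM_n^{5i}$. On $I_n$, define
\[
v:=L_n\sum_{c\subset I_n}j(c)\chi_c,\qquad w:=\omega+(w_n-\omega)\sum_{c\subset I_n}\chi_c.
\]
Outside $(0,1]$, set $v:=0$ and $w:=\omega$. Then $w_n\leq w\leq1$ on $I_n$, and
\begin{equation}\label{eq_onplateau}
w=w_n\quad\text{and}\quad v\in\{L_n,2L_n,\ldots,M_nL_n\}\quad\text{on }T_n.
\end{equation}

\begin{lemma}\label{lem_regular}
The functions $v,w$ belong to $C^\infty(\R)$ in Case A, and to $C^k(\R)$ in Case B.
\end{lemma}
\begin{proof}
The function $\omega$ is smooth. The functions $v$ and $w-\omega$ are smooth on $(0,\infty)$ and vanish on $(-\infty,0]$. So it suffices to show that their derivatives of the relevant orders $i\geq0$ tend to zero as $t\to0^+$. On $I_n$, Leibniz' rule gives
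\[
|v^{(i)}|+|(w-\omega)^{(i)}|\lesssim_iM_n^{5i+1}\max_{l\leq i}\sup_{I_n}|\omega^{(l)}|.
\]
In Case A, the right-hand side is $\lesssim_i2^{(5i+1)n^2+2in}\exp(-2^{(n-1)/2})$. In Case B, it is $\lesssim2^{n(11k+2-\kappa)}$ for $i\leq k$. Both quantities tend to zero.
\end{proof}

We use the coordinates $a:=y-t^2$ and $b:=z-t^3$, and define
\begin{align*}
\phi(t,y,z)&:=(ab-w(t))^m+v(t)&&\text{in Case A},\\
\phi(t,y)&:=a^m+w(t)^{m-2}a^2+v(t)&&\text{in Case B}.
\end{align*}
Let $D\subset\R^N$ be the set where $(t,a,b)\in[-1,1]^3$, respectively $(t,a)\in[-1,1]^2$, and let $S$ be the graph of $\phi$ over $D$. We have $\partial_y^m\partial_z^m\phi=(m!)^2$ in Case A and $\partial_y^m\phi=m!$ in Case B. Together with Lemma \ref{lem_regular}, this shows that $S$ has the asserted regularity and type.

The change of coordinates preserves Lebesgue measure, and $\nabla\phi$ is bounded on $D$. Hence $\sigma$ is comparable to Lebesgue measure in the coordinates $(t,a,b)$, respectively $(t,a)$, which we use from now on. An affine function $\alpha_0+\alpha_1t+\alpha_2y+\alpha_3z$ takes the form
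\begin{equation}\label{eq_affine}
P(t)+\alpha_2a+\alpha_3b,\quad\text{where}\quad P(t)=\alpha_0+\alpha_1t+\alpha_2t^2+\alpha_3t^3,
\end{equation}
with $\alpha_3=0$ in Case B.

\section{Upper bounds}\label{sec_upper}

The aim of this section is the following result.

\begin{proposition}\label{prop_knapp}
In both cases, $S$ satisfies Knapp's condition with exponent $\theta$.
\end{proposition}

We shall use the classical sublevel set estimate
\begin{equation}\label{eq_sublevel}
|\{s\in I:|h(s)|\leq\eps\}|\lesssim_j(\eps/\lambda)^{1/j}
\end{equation}
for real functions $h$ in two situations. It holds on any interval $I$ on which $|h^{(j)}|\geq\lambda$; see \cite[\S2]{CCW99}. By Remez' inequality, it also holds for $I=[-1,1]$ if $h$ is a polynomial of degree at most $j$ with a coefficient of modulus at least $\lambda$.

\subsection{Slabs}
Fix an affine function $\ell$ on $\R^N$ and $\eps\in(0,1)$. Set
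\[
r:=\eps^{1/m},\qquad Y:=\{\xi\in D:|\phi(\xi)-\ell(\xi)|\leq\eps\},
\]
and let $Y_t$ denote the slice of $Y$ on which the first coordinate equals $t$. All bounds below are uniform in $\ell$ and $\eps$.

\begin{lemma}\label{lem_slice}
If $0<|t|\leq1$, then
\begin{equation}\label{eq_slice}
|Y_t|\lesssim\eps^\theta\,G(r\vee w(t)).
\end{equation}
In Case A, the following more precise statements hold with $\varrho:=(r\vee w(t))^{1/2}/(4\sqrt m)$.
\begin{itemize}
\item[(i)] The set $Y_t\cap[-\varrho,\varrho]^2$ has area $\lesssim r$.
\item[(ii)] For fixed $a\neq0$, the set $\{b:(a,b)\in Y_t\}$ has length $\lesssim r/|a|$. The same holds with $a$ and $b$ interchanged.
\end{itemize}
\end{lemma}
\begin{proof}
Write $w=w(t)$. By \eqref{eq_affine}, the function $v-\ell$ is affine on each slice, so it does not affect derivatives of order at least two in $a$ and $b$.

Consider Case A. Assertion (ii) follows from \eqref{eq_sublevel} and $\partial_b^m\phi=m!\,a^m$. Assertion (i) is trivial if $r\geq w$, so assume $r<w$. On the square $[-\varrho,\varrho]^2$, the quantity $s:=ab-w$ satisfies $s\leq-w/2$, and $(m-1)(a+b)^2\leq w/4$. Therefore
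\[
|(\partial_a+\partial_b)^2\phi|=m|s|^{m-2}\,\big|(m-1)(a+b)^2+2s\big|\gtrsim w^{m-1}.
\]
Applying \eqref{eq_sublevel} on lines parallel to the diagonal, we bound the area in (i) by a constant times
\[
w^{\frac12}(\eps/w^{m-1})^{\frac12}=w(r/w)^{\frac m2}\leq r.
\]
By (i) and (ii), $|Y_t|\lesssim r+r\int_\varrho^1a^{-1}\d a\lesssim r\,G(r\vee w)$, which is \eqref{eq_slice}.

In Case B, we have $\partial_a^m\phi=m!$ and, since $m$ is even, $\partial_a^2\phi\geq2w^{m-2}$. Thus \eqref{eq_sublevel} yields
\[
|Y_t|\lesssim r\left(\frac r{r\vee w}\right)^{\frac m2-1}\leq r\left(\frac r{r\vee w}\right)^{\frac1{2\kappa}}=\eps^\theta\,G(r\vee w).\qedhere
\]
\end{proof}

On $I_n$, the factor $G$ in \eqref{eq_slice} can be as large as $M_n$. The next lemma says that this only matters on about one plateau out of $M_n$.

\begin{lemma}\label{lem_stair}
Let $h:[-1,1]\to\R$ be smooth and convex, let $P$ be a real polynomial of degree at most three, and let $J\subset I_n$ be an interval. Assume $\eps\leq L_n/4$. Then there exists $Z\subset J$ with
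\[
|Z|\lesssim M_n^{-1}|J|+M_n^{-2},
\]
such that, for every $t\in(J\cap T_n)\setminus Z$,
\begin{equation}\label{eq_stair}
|\{s\in[-1,1]:|h(s)+v(t)-P(t)|\leq\eps\}|\lesssim\eps/L_n.
\end{equation}
\end{lemma}
\begin{proof}
Write $M=M_n$ and $L=L_n$. After subtracting the same constant from $h$ and $P$, we may assume $\min h=0$. Define
\[
Z:=\{t\in J\cap T_n:|P(t)-v(t)|<L/2\}.
\]
Unless $P$ is constant, $P/L$ takes one of the values $\frac12,\frac32,\ldots,M+\frac12$ at no more than $3(M+1)$ points. In either case, we can split $J$ into at most $3M+4$ intervals $J'$, on each of which the inequality $|P-jL|<L/2$ holds for at most one label $j\in\{1,\ldots,M\}$. The cells with a given label cover a subset of $J'$ of measure at most $|J'|/M+2M^{-3}$. Summing over $J'$ gives the bound for $|Z|$.

Now let $t\in(J\cap T_n)\setminus Z$. If $P(t)-v(t)\leq-L/2$, then the set in \eqref{eq_stair} is empty. Otherwise $P(t)-v(t)\geq L/2$, and $h\geq L/4$ on this set. Its points lie within distance $2$ of a zero of $h$, so convexity gives $|h'|\geq L/8$ there. Consequently, the set consists of at most two intervals, each of length at most $16\eps/L$.
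\end{proof}

\begin{proposition}\label{prop_slab}
For every interval $J\subset[-1,1]$,
\begin{equation}\label{eq_slab}
\int_J|Y_t|\d t\lesssim\eps^\theta|J|^{\frac12}.
\end{equation}
\end{proposition}
\begin{proof}
If $t<0$, then \eqref{eq_slice} and \eqref{eq_param} give $|Y_t|\lesssim\eps^\theta|t|^{-1/2}$, so the contribution of $J\cap[-1,0]$ is acceptable. Since the lengths of the $I_n$ decrease geometrically, $\sum_n|J\cap I_n|^{1/2}\lesssim|J|^{1/2}$. We may therefore assume $J\subset I_n$, and we write $M=M_n$, $L=L_n$.

If $\eps\geq L^2$, then $r\geq L$. Hence $G(r\vee w)\leq G(L)\lesssim2^{n/2}\leq|J|^{-1/2}$, and \eqref{eq_slab} follows from \eqref{eq_slice}.

Assume from now on that $\eps<L^2$. Then $\eps\leq L/4$ and $\eps/L\leq\eps^{1/2}\leq\eps^\theta$. Since $w\geq w_n$ on $I_n$, estimate \eqref{eq_slice} gives
\begin{equation}\label{eq_crude}
|Y_t|\lesssim\eps^\theta M\quad\text{for all }t\in J.
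\end{equation}
We claim that also
\begin{equation}\label{eq_fine}
\int_J|Y_t|\d t\lesssim\eps^\theta\left(|J|+M^{-1}\right).
\end{equation}
These two bounds imply \eqref{eq_slab}, because $(M|J|)\wedge M^{-1}\leq|J|^{1/2}$.

By \eqref{eq_plateau} and \eqref{eq_crude}, the set $J\setminus T_n$ contributes $\lesssim\eps^\theta M^{-1}$ to \eqref{eq_fine}. On $J\cap T_n$, the function $w$ is constant. Write $\ell$ as in \eqref{eq_affine}.

In Case B, apply Lemma \ref{lem_stair} to the convex function $h(a)=a^m+w_n^{m-2}a^2-\alpha_2a$. Using \eqref{eq_crude} on $Z$ and \eqref{eq_stair} elsewhere, we obtain
\[
\int_{J\cap T_n}|Y_t|\d t\lesssim\eps^\theta M|Z|+|J|\,\frac\eps L\lesssim\eps^\theta\left(|J|+M^{-1}\right).
\]

In Case A, we have $\eps^\theta=r$, and the number $\varrho$ of Lemma \ref{lem_slice} does not depend on $t\in T_n$. By part (i) of that lemma, the points with $|a|\vee|b|\leq\varrho$ contribute $\lesssim r|J|$. Next, fix $a$ with $\varrho\leq|a|\leq1$, and apply Lemma \ref{lem_stair} to $h(b)=(ab-w_n)^m-\alpha_2a-\alpha_3b$, which is convex since $m$ is even. Using Lemma \ref{lem_slice}(ii) on the exceptional set, we find
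\[
|\{(t,b):t\in J\cap T_n,\ (a,b)\in Y_t\}|\lesssim\frac r{|a|}\left(M^{-1}|J|+M^{-2}\right)+|J|\,\frac\eps L.
\]
As $\int_\varrho^1a^{-1}\d a\lesssim G(w_n)\lesssim M$, integration in $a$ yields the bound $\lesssim r(|J|+M^{-1})$. The points with $|b|\geq\varrho$ are handled in the same way. This proves \eqref{eq_fine}.
\end{proof}

\subsection{Convex bodies}
It remains to gain a power of the horizontal width of a convex body.

\begin{proof}[Proof of Proposition \ref{prop_knapp}]
By John's theorem, we may assume that $K\subset\R^{N+1}$ is an ellipsoid. Let $2\eps$ be the length of its longest vertical chord, and let $\rho$ be the shortest semi-axis of its projection to $\R^N$. Then $\rho^N\eps\lesssim|K|$. Moreover, there exist affine functions $\ell,\Lambda$ on $\R^N$, with $|\nabla\Lambda|=1$ in the original coordinates, such that $S\cap K$ lies over the set
\[
W:=\{\xi\in D:|\phi(\xi)-\ell(\xi)|\leq\eps,\ |\Lambda(\xi)|\leq\rho\}.
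\]
Since $N\theta\leq\frac1{30}$, it suffices to prove that
\begin{equation}\label{eq_goal}
|W|\lesssim(\rho\wedge1)^{\frac1{30}}\,\eps^\theta.
\end{equation}
The trivial bound $|W|\lesssim\rho\wedge1$ settles the case $\eps\geq1$. If $\eps<1\leq\rho$, then we use Proposition \ref{prop_slab} with $J=[-1,1]$. So assume $\eps,\rho<1$, and set $\eta:=\rho^{1/5}$.

Write $\Lambda=P(t)+\alpha_2a+\alpha_3b$ as in \eqref{eq_affine}, where $\alpha_1^2+\alpha_2^2+\alpha_3^2=1$. By \eqref{eq_sublevel}, the set $\{t\in[-1,1]:|P(t)|\leq3\eta\}$ consists of at most three intervals of length $\lesssim\eta^{1/3}$. By Proposition \ref{prop_slab}, the corresponding part of $W$ has measure
\[
\lesssim\eta^{\frac16}\eps^\theta=\rho^{\frac1{30}}\eps^\theta.
\]
Let $W'$ be the remaining part of $W$, on which $|P(t)|>3\eta$. There $|\alpha_2a+\alpha_3b|\geq3\eta-\rho\geq2\eta$.

\medskip
\noindent{\bf Case B.} On $W'$ we have $|a|\geq\eta$, and on this range $\partial_a^2\phi\geq\eta^m$. Hence \eqref{eq_sublevel} gives $|W'|\lesssim(\eps\eta^{-m})^{1/2}$. We take a weighted geometric mean with the bound $|W'|\lesssim\rho$. Since $m\theta\leq2$,
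\[
|W'|\lesssim\rho^{1-2\theta}(\eps\eta^{-m})^\theta\leq\rho^{\frac35-2\theta}\eps^\theta,
\]
which proves \eqref{eq_goal}.

\medskip
\noindent{\bf Case A.} On $W'$ we have $|a|\vee|b|\geq\eta$. The following argument is symmetric in $a$ and $b$, so we only consider the points with $|a|\geq\eta$. Split them into two sets $W_1,W_2$, according to whether $s:=ab-w(t)$ satisfies $|s|\geq\eta^4$ or $|s|<\eta^4$.

For fixed $t$ and $|a|\geq\eta$, the condition $|s|\geq\eta^4$ defines at most two intervals of values of $b$, on which $\partial_b^2\phi=m(m-1)a^2s^{m-2}\geq\eta^{4m}$. Thus $|W_1|\lesssim\rho\wedge(\eps\eta^{-4m})^{1/2}$, and so
\[
|W_1|\lesssim\rho^{1-\frac2m}\,\eps^{\frac1m}\eta^{-4}=\rho^{\frac15-\frac2m}\eps^{\frac1m}.
\]
On $W_2$, we multiply $\Lambda$ by $a$ and obtain
\[
|\alpha_2a^2+P(t)a+\alpha_3w(t)|=|a\Lambda-\alpha_3s|\leq\rho+\eta^4\leq2\eta^4.
\]
For fixed $t$, the left-hand side is the modulus of a polynomial in $a$ of degree at most two, whose linear coefficient has modulus at least $\eta$. By \eqref{eq_sublevel}, this confines $a$ to a set of length $\lesssim\eta^{3/2}$. For each such $a$, Lemma \ref{lem_slice}(ii) confines $b$ to a set of length $\lesssim\eps^{1/m}/\eta$. Therefore
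\[
|W_2|\lesssim\eta^{\frac12}\eps^{\frac1m}=\rho^{\frac1{10}}\eps^{\frac1m},
\]
and \eqref{eq_goal} follows.
\end{proof}

In Case A, the exponent $1/m$ cannot be increased. Indeed, for small $\eps$, the points of $D$ with $t<0$ and $|ab-w(t)|\leq\eps^{1/m}$ form a set of measure $\gtrsim\eps^{1/m}$ on which $0\leq\phi\leq\eps$.

\section{Lower bounds}\label{sec_lower}

We now test \eqref{eq_ext} on all $M_n$ heights at once. Let $A_n\subset S$ be the part of the graph which lies over
\begin{align*}
&\{t\in T_n,\ w_n^{1/2}\leq a\leq w_n^{1/4},\ 0\leq ab\leq w_n\}&&\text{in Case A},\\
&\{t\in T_n,\ |a|\leq w_n\}&&\text{in Case B}.
\end{align*}

\begin{lemma}\label{lem_lower}
Let $R_n:=w_n^{-m}$. For all sufficiently large $n$, there exists $X_n\subset B_{R_n}$ such that
\begin{equation}\label{eq_three}
\sigma(A_n)\gtrsim2^{-n}M_nR_n^{-\theta},\qquad|X_n|\gtrsim\frac{R_n}{M_n},\qquad|\widehat{\mathbf 1_{A_n}\sigma}|\gtrsim\sigma(A_n)\ \text{ on }X_n.
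\end{equation}
\end{lemma}
\begin{proof}
For fixed $t\in T_n$, the slice of the set above has measure $\frac14M_nw_n$ in Case A, and $2w_n$ in Case B. In both cases this is comparable to $M_nR_n^{-\theta}$. Together with \eqref{eq_plateau}, this gives the first bound.

Let $X_n$ be the set of $x=(x',x_{N+1})\in\R^N\times\R$ such that
\[
|x'|\leq\frac1{10},\qquad|x_{N+1}|\leq\frac{R_n}{10},\qquad\operatorname{dist}\Big(x_{N+1},\frac{2\pi}{L_n}\Z\Big)\leq\frac1{10M_nL_n}.
\]
The last condition defines a periodic set of density comparable to $M_n^{-1}$. Its period is $o(R_n)$, since $w_n\leq L_n$. This gives the second bound.

If $\xi=(\xi',\xi_{N+1})\in A_n$, then $|\xi'|\leq3$. By \eqref{eq_onplateau}, we also have $\xi_{N+1}=jL_n+e$ for some integer $1\leq j\leq M_n$ and some $0\leq e\leq2R_n^{-1}$. For $x\in X_n$, it follows that
\[
\operatorname{dist}(x\cdot\xi,2\pi\Z)\leq\frac3{10}+\frac1{10}+\frac2{10}<\frac\pi3.
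\]
Hence $\cos(x\cdot\xi)\geq\frac12$, which gives the third bound.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_smooth} and \ref{thm_finite}]
We first pass to dimension $d>N+1$. Let $Q:=[-1,1]^{d-N-1}$, and replace $S$ by the cylinder $S\times Q$. After a permutation of coordinates, this is a graph with the same regularity and the same bound on the type. If $K_\zeta$ denotes the section of a convex body $K\subset\R^d$ at $\zeta\in Q$, then Proposition \ref{prop_knapp} and H\"older's inequality give
\[
\int_Q\sigma(K_\zeta)\d\zeta\lesssim\int_Q|K_\zeta|^\theta\d\zeta\lesssim|K|^\theta.
\]
So the cylinder satisfies Knapp's condition with exponent $\theta$. The bounds \eqref{eq_three} remain valid for the sets $A_n\times Q$ and $X_n\times Q$, and the latter lies in $B_{R_n}$ for large $n$.

It remains to disprove \eqref{eq_ext}. With $\vartheta:=p'/q$, the bounds \eqref{eq_three} imply
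\begin{equation}\label{eq_quotient}
\left(\frac{\|\widehat{\mathbf 1_{A_n}\sigma}\|_{L^{q,\infty}(B_{R_n})}}{\|\mathbf 1_{A_n}\|_{L^p(\sigma)}}\right)^{p'}\gtrsim_{p,q}\sigma(A_n)|X_n|^\vartheta\gtrsim_{p,q}2^{-n}M_n^{1-\vartheta}R_n^{\vartheta-\theta}.
\end{equation}

In Case A, take $\vartheta=\theta=1/m$. We have $\log R_n=mM_n$ and $2^n=M_n^{1/n}$. Hence the right-hand side of \eqref{eq_quotient} equals $(\log R_n)^{1-p'/q-o(1)}$. This is \eqref{eq_logloss}, and Theorem \ref{thm_smooth} is proved.

In Case B, we have $M_n=4^n$ and $R_n=2^{4\kappa mn}$. Set $\delta:=1/(16\kappa m)<\theta$. Since $R_n\geq M_n$, the right-hand side of \eqref{eq_quotient} increases with $\vartheta$. For $\vartheta\geq\theta-\delta$, it is therefore at least
\[
2^{-n}\,4^{n(1-\theta)}\,R_n^{-\delta}=2^{n(\frac34-2\theta)},
\]
which tends to infinity. This proves Theorem \ref{thm_finite}.
\end{proof}

\end{document}
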